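\documentclass[oneside,a4paper,12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ZZ}{\mathsf{Z}}
\newcommand{\QQ}{\mathsf{Q}}
\newcommand{\alt}{{\textstyle\bigwedge}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
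\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Character varieties, semistable bundles\\ and the lower central series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M(n,d)$ be the moduli space of semistable bundles of rank $n$ and degree $d$ on a compact Riemann surface of genus $g\geq 2$, and let $m=\gcd(n,d)$. For $d=0$ this is the $U(n)$-character variety of the surface. For all $n$ and $d$ we describe the ordinary rational cohomology of $M(n,d)$ and of its stable locus, with their weights, by derived functors of the homology algebra of the moduli stacks. For $m\geq 2$ we deduce that the top non-zero cohomology group of the stable locus lies in codegree $2m-1$, and that it is the $m$-th lower central series quotient of the fundamental group of the surface (punctured if $n\nmid d$). For $m\geq 3$ and $(g,n)\neq(2,3)$ we show that $M(n,d)$ has the cohomology of $(S^1)^{2g}\times\C P^\infty$ below degree $2m+2$. The additional classes in degree $2m+2$ form the target of the $(m-1)$-st Johnson homomorphism.
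\end{abstract}

\section{Introduction}\label{sec:intro}

For a finitely generated group $G$, the equivariant homology of $\Hom(G,U(n))$ tends to be far more accessible than the homology of the character variety $\Hom(G,U(n))/U(n)$. The best known instance is $G=\pi_1(\Sigma)$, where $\Sigma$ is a compact Riemann surface of genus $g\geq 2$. The character variety is then the case $d=0$ of the moduli space $M(n,d)$ of semistable bundles of rank $n$ and degree $d$ on $\Sigma$ \cite{NS}.

The equivariant Betti numbers are known for all $n$ and $d$ by the work of Harder--Narasimhan and Atiyah--Bott \cite{HN,AB}. They give the Betti numbers of $M(n,d)$ when
\[
m=\gcd(n,d)
\]
is one. When $m>1$ the stabilisers jump in dimension, and $M(n,d)$ is singular unless $g=n=2$. Its intersection cohomology was computed by Mozgovoy and Reineke \cite{MR}, see also \cite{BDIKP,FST}. Its ordinary cohomology was computed in rank two by Cappell, Lee and Miller \cite{CLM}, and Ramras \cite{Ramras} identified the limit of $M(n,0)$ as $n\to\infty$. We know of no description for general finite rank. This paper gives one. Throughout, homology has rational coefficients.

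Following Gritschacher \cite{Gr}, we treat all ranks together. Direct sum makes
\[
A=\bigoplus_{n\geq 0}H_\ast^{U(n)}(\Hom(G,U(n)))
\]
a graded commutative algebra. In \cite{Gr} the higher Hochschild homology of $A$ is used to describe the equivariant homology for $G\times \Z^r$ when $G$ is free, and the lack of a counterpart for character varieties is pointed out. The further structure we need is a derivation $\partial$ of $A$ of degree two. It is the action of the generator of $H_2(BU(1))$, where $BU(1)$ acts by tensoring a representation with a line.

Choose a resolution $(\Lambda(\Q[\partial]\otimes V),\delta)\to A$ which is free as a commutative algebra with a derivation. Setting $\partial=0$, and then passing to indecomposables, gives complexes
\begin{equation}\label{eq:ZQ}
\ZZ(A)=(\Lambda V,\delta),\qquad \QQ(A)=(V,\delta).
\end{equation}
Their homology groups $H_k$ inherit two gradings from $A$. We call the grading by rank \emph{charge}, and the grading by homological degree \emph{weight}. Subscripts record them in this order.

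\subsubsection*{A spectral sequence for character varieties}

Write $R_n=\Hom(G,U(n))/U(n)$, and let $R_n^{\mathrm{red}}$ be the locus of reducible representations.

\begin{theorem}\label{thm:ss}
For every finitely generated group $G$ and every $n\geq 1$ there are first quadrant spectral sequences
\begin{align*}
E^2_{k,w}=H_k(\ZZ(A))_{n,w}&\Longrightarrow H_{k+w}(R_n),\\
E^2_{k,w}=H_k(\QQ(A))_{n,w}&\Longrightarrow H_{k+w}(R_n,R_n^{\mathrm{red}}).
\end{align*}
\end{theorem}

This is a rational version, valid in each finite rank, of Lawson's Bott cofibre sequence in deformation $K$-theory \cite{Lawson}.

\subsubsection*{Semistable bundles}

Write $(n,d)=m(n_0,d_0)$, and let $\Bun^{ss}_{n,d}$ be the stack of semistable bundles. We now take
\begin{equation}\label{eq:A}
A=\bigoplus_{\ell\geq 0}H_\ast(\Bun^{ss}_{\ell n_0,\ell d_0}),
\end{equation}
and give the $\ell$-th summand charge $\ell$. This algebra is dual to the rings studied in \cite{AB}. Its product is given by the Whitney sum formula, and $\partial$ by the formula for the Chern classes of a twist. Let $M^s(n,d)\subseteq M(n,d)$ be the stable locus, a smooth variety of complex dimension $D=n^2(g-1)+1$.

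\begin{theorem}\label{thm:model}
For all $n$ and $d$, the graded pieces of Deligne's weight filtration are
\begin{align*}
\gr^W_wH^{k+w}(M(n,d))&\cong H_k(\ZZ(A))_{m,w}^\vee,\\
\gr^W_wH_c^{k+w}(M^s(n,d))&\cong H_k(\QQ(A))_{m,w}^\vee.
\end{align*}
Both vanish for $k\geq m$. Moreover, $H_\ast(\QQ(A))$ is the cokernel of $\partial$ acting on the Harrison homology of $A$ with trivial coefficients.
\end{theorem}

The same argument extends the Hochschild homology description of \cite[Theorem 1.6]{Gr}, additively, to the groups $\pi_1(\Sigma)\times\Z^r$ and to their character varieties (Corollary \ref{cor:hh}).

Theorem \ref{thm:model} makes every Betti number the dimension of a homology group of an explicit complex (Lemma \ref{lem:bar}). We do not obtain a closed formula for all of them. The next two theorems evaluate the complexes in a range of degrees that grows with $m$.

\subsubsection*{The lower central series}

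Let $H=H_1(\Sigma)$, and let $\omega\in\alt^2H$ be dual to the intersection form. Define a graded Lie algebra
\[
\p=\begin{cases}\Lie(H)/(\omega)&\text{if }n\mid d,\\ \Lie(H)&\text{if }n\nmid d.\end{cases}
\]
Then $\p_m$ is the $m$-th rational lower central series quotient of $\pi_1(\Sigma)$ in the first case \cite{Labute}, and of $\pi_1(\Sigma\smallsetminus\text{disc})$ in the second.

\begin{theorem}\label{thm:top}
Let $m\geq 2$. Then $H^i_c(M^s(n,d))=0$ for $i<2m-1$, and
\[
H_c^{2m-1}(M^s(n,d))\cong\p_m,
\]
pure of weight $m$. Equivalently, the highest non-zero rational cohomology group of $M^s(n,d)$ is $H^{2D-2m+1}(M^s(n,d))\cong\p_m^\vee$.
\end{theorem}

Put $\h_k=H_1(\p;\p)_{k+2}$, where $\p$ acts on itself by the adjoint action. If $n\nmid d$, this is the space of derivations of $\p$ of degree $k$ that annihilate $\omega$. If $n\mid d$, it is the space of derivations of degree $k$ modulo inner ones. These are the targets of the $k$-th Johnson homomorphism for a surface with one boundary component and for a closed surface, see \cite{Morita}.

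\begin{theorem}\label{thm:low}
Let $m\geq 3$ and $(g,n)\neq(2,3)$. The determinant and an ample class $\theta$ define a map
\[
H^\ast(\Pic^d\Sigma)\otimes\Q[\theta]\longrightarrow H^\ast(M(n,d))
\]
which is bijective in degrees at most $2m+1$. In degree $2m+2$ it is injective, and
\[
H^{2m+2}(M(n,d))\cong \big(H^\ast(\Pic^d\Sigma)\otimes\Q[\theta]\big)^{2m+2}\oplus\h_{m-1}.
\]
The summand $\h_{m-1}$ is non-zero and pure of weight $m+3$.
\end{theorem}

In particular, under these hypotheses the character variety $\Hom(\pi_1(\Sigma),U(n))/U(n)$ has the rational homology of Ramras's limit through degree $2n+1$, and this range is optimal. The identifications with $\p_m$ and $\h_{m-1}$ are equivariant for the mapping class group (Remark \ref{rem:equivariance}).

Several ideas in the proofs come from elsewhere. The derivation $\partial$ is the translation operator of Joyce \cite{Joyce}. The Koszul dual of an algebra like $A$, with an action of the Weyl algebra, was used for symmetric quivers by Dotsenko, Feigin and Reineke \cite{DFR}. Degeneration by purity goes back to Deligne \cite{Deligne}. The passage from a vanishing line for derived indecomposables to homology near the edge of a stable range follows the strategy of Galatius, Kupers and Randal-Williams \cite{GKRW}.

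\subsubsection*{Organisation of the paper}

Section \ref{sec:algebra} gives two descriptions of $\ZZ(A)$. Theorem \ref{thm:ss} is proved in Section \ref{sec:ss}, and Theorem \ref{thm:model} in Section \ref{sec:bundles}. In Section \ref{sec:top} we find the Lie algebra $\p$ in the minimal model of $A$ and prove Theorem \ref{thm:top}. Section \ref{sec:low} proves Theorem \ref{thm:low}, and Section \ref{sec:example} has numerical examples.

\section{Algebras with a derivation}\label{sec:algebra}

\subsection{Resolutions}

Our rational vector spaces are graded by charge $\ell$, weight $w$ and \emph{resolution degree} $k\geq0$. The \emph{degree} of an element is $k+w$, and it governs signs. Differentials lower $k$ by one and preserve $\ell$ and $w$. We write $\Lambda X$ for the free graded commutative algebra on $X$, and $X^\vee$ for the graded dual. Apart from one localisation in Section \ref{sec:low}, our algebras have the form $\Q\oplus A^+$ with $A^+$ in positive charge.

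\begin{definition}
A \emph{$\partial$-algebra} is a differential graded commutative algebra with a derivation $\partial$ which commutes with the differential, preserves $\ell$ and $k$, and raises $w$ by two.

Let $A$ be a $\partial$-algebra concentrated in resolution degree zero. A \emph{resolution} of $A$ is a quasi-isomorphism of $\partial$-algebras
\[
P=(\Lambda W,\delta)\longrightarrow A,\qquad W=\Q[\part]\otimes V,
\]
with $V$ in positive charge.
\end{definition}

Resolutions are constructed by successively adjoining generators, and one may begin with generators mapping to any prescribed elements of $A^+$. The complexes (\ref{eq:ZQ}) are $\ZZ(A)=P/(\partial W)$ and its indecomposables. Note that $P$ is also a free resolution of the underlying algebra. Its indecomposables $W$ therefore compute the Harrison homology of $A$ with trivial coefficients.

Let $T(X)=\Lambda^{\geq1}(\Q[\partial]\otimes X)$ be the monad for non-unital $\partial$-algebras. If $F$ is one of the functors $\Lambda^{\geq 1}$, $\Lambda^{\geq2}$ or $\mathrm{id}=\Lambda^{\geq1}/\Lambda^{\geq2}$, then setting $\partial=0$ and multiplying defines a right action $FT\to F$. We can thus form the simplicial bar construction $FT^\bullet A^+$.

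\begin{lemma}\label{lem:bar}
The chain complex of $FT^\bullet A^+$ is quasi-isomorphic to $(FV,\delta)$. For $F=\Lambda^{\geq1}$ the quasi-isomorphism is multiplicative. In particular, $\ZZ(A)$ and $\QQ(A)$ do not depend on the resolution, up to quasi-isomorphism.
\end{lemma}

\begin{proof}
Consider the maps $FT^\bullet A^+\leftarrow FT^\bullet P^+\to FV$, with the total complex in the middle. The first is a quasi-isomorphism, because $F$ and $T$ preserve quasi-isomorphisms over $\Q$. So is the second, because after forgetting $\delta$ we have $P^+=TV$, and $FT^\bullet TV\to FV$ has an extra degeneracy. Both respect shuffle products.
\end{proof}

\subsection{A twisted Hochschild complex}\label{sec:twisted}

Let $sW$ be a copy of $W$ with weight raised by two and resolution degree raised by one. On
\[
K(P)=\Lambda(W\oplus sW)
\]
extend $s$ to an odd derivation with $s^2=0$, and extend $\delta$ by $\delta s=-s\delta$. Let $\iota$ be the derivation with $\iota(v)=0$ and $\iota(sv)=\partial v$ for $v\in W$. Then $\iota(sp)=\partial p$ for all $p\in P$, so $\delta\iota+\iota\delta=0$. We give $K(P)$ the differential $\delta+\iota$.

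The number of factors from $sW$ defines an increasing filtration of $K(P)$. Its quotients are the graded symmetric powers $\Lambda^j_P(s\Omega_P)$ of the shifted K\"ahler differentials. Up to regrading, their sum is the Hochschild--Kostant--Rosenberg model for the Hochschild complex of $A$. The point is that these quotients do not involve $\partial$.

\begin{lemma}\label{lem:koszul}
The projection $K(P)\to\ZZ(A)$ is a quasi-isomorphism. If $x_0$ is an even basis vector of $V$ of resolution degree zero and $x_1=\partial x_0$, then so is
\[
K(P)/(x_0,x_1,sx_0)\longrightarrow \ZZ(A)/(x_0).
\]
\end{lemma}

\begin{proof}
We have $W=V\oplus\partial W$, and $\iota$ maps $sW$ isomorphically onto $\partial W$. So the $\iota$-homology of $K(P)$ is $\Lambda V$, and that of the displayed quotient is $\Lambda V/(x_0)$. Now use the spectral sequence of the double complex.
\end{proof}

\section{A simplicial resolution of character varieties}\label{sec:ss}

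To cover bundles of arbitrary degree, we prove Theorem \ref{thm:ss} in a slightly more general form. Fix a central element $J\in G$ and a scalar $\zeta\in U(1)$, and consider only representations on which $J$ acts by $\zeta$. The algebra $A$ and the spaces $R_n$ are defined accordingly. Taking $J=1$ and $\zeta=1$ imposes no condition.

\begin{construction}\label{cons:bar}
Let $\cX=\bigsqcup_{n\geq1}[\Hom_\zeta(G,U(n))/U(n)]$ be the topological stack of such non-zero representations. Let $\mathcal L=[\ast/U(1)]$ be the stack of Hermitian lines. For a stack $\cY$ put
\[
\mathbf S^{\geq j}\cY=\bigsqcup_{r\geq j}[\cY^r/\mathfrak S_r],\qquad \mathbf T\cY=\mathbf S^{\geq1}(\mathcal L\times\cY).
\]
An object of $\mathbf T\cY$ is a finite non-empty family of pairs $(L_i,y_i)$. Taking unions of families and tensor products of lines makes $\mathbf T$ a monad. It acts on $\cX$ by $(L_i,\rho_i)_i\mapsto\bigoplus_iL_i\otimes\rho_i$. It acts from the right on $\mathbf S^{\geq j}$ by taking unions and forgetting the lines. We obtain simplicial stacks
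\[
\cB'_\bullet=\mathbf S^{\geq2}\mathbf T^\bullet\cX\ \subseteq\ \cB_\bullet=\mathbf S^{\geq1}\mathbf T^\bullet\cX .
\]
Sending an object to the isomorphism class of the sum of all representations occurring in it defines augmentations $\cB_\bullet(n)\to R_n$ and $\cB'_\bullet(n)\to R_n^{\mathrm{red}}$ on the parts of total rank $n$.
\end{construction}

The Pontryagin algebra of $\mathcal L$ is $\Q[\partial]$, with $\partial$ primitive. The K\"unneth theorem therefore gives
\begin{equation}\label{eq:E1}
H_\ast(\cB_\bullet)=\Lambda^{\geq1}T^\bullet A^+,\qquad H_\ast(\cB'_\bullet)=\Lambda^{\geq2}T^\bullet A^+ .
\end{equation}

\begin{proposition}\label{prop:descent}
The maps $|\cB_\bullet(n)|\to R_n$ and $|\cB'_\bullet(n)|\to R_n^{\mathrm{red}}$ are isomorphisms on rational homology.
\end{proposition}

\begin{proof}
The stack $\cB_k(n)$ is a finite disjoint union of quotients $[Y/K]$, where $K$ is a compact Lie group acting on a compact semialgebraic set $Y$. The preimage in $Y$ of a point $x\in R_n$ is a finite union of orbits. By equivariant triangulation \cite{PS}, it has a basis of invariant neighbourhoods which deformation retract onto it equivariantly. Hence the stalk at $x$ of the derived direct image of $\Q$ from $\cB_k(n)$ is the cochain complex of the fibre over $x$. These direct images lie in non-negative degrees, so totalisation over $k$ commutes with taking stalks. It thus suffices to show that the realisation of each simplicial fibre is rationally acyclic.

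Let $x=[\rho_1^{\oplus m_1}\oplus\dots\oplus\rho_r^{\oplus m_r}]$, with the $\rho_i$ irreducible and distinct. By Schur's lemma, the stack of non-zero sums of copies of the $\rho_i$ is
\[
\cX_x=\bigsqcup_{(n_1,\dots,n_r)\neq0}[\ast/U(n_1)\times\dots\times U(n_r)].
\]
The fibre of $\cB_\bullet(n)$ is the part of $\mathbf S^{\geq1}\mathbf T^\bullet\cX_x$ with multiplicities $(m_1,\dots,m_r)$. Since $H_\ast(BU(j))$ is the $j$-th symmetric power of $H_\ast(BU(1))$, we have $H_\ast(\cX_x)=T(X)$, where $X$ has as a basis the points $\rho_1,\dots,\rho_r$. The complex $\Lambda^{\geq1}T^\bullet T(X)$ has homology $\Lambda^{\geq1}X$. Its part with the given multiplicities is spanned by the single monomial $\rho_1^{m_1}\cdots\rho_r^{m_r}$, in degree zero. This proves the first claim.

For reducible $x$ this monomial lies in $\Lambda^{\geq2}X$, and the same argument proves the second claim.
\end{proof}

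\begin{proof}[Proof of Theorem \ref{thm:ss}]
Take the spectral sequences of the skeletal filtrations of $\cB_\bullet(n)$ and of the pair $(\cB_\bullet(n),\cB'_\bullet(n))$. Their $E^2$-pages are given by (\ref{eq:E1}) and Lemma \ref{lem:bar}, and their abutments by Proposition \ref{prop:descent}.
\end{proof}

After adjoining the empty family, $\cB_\bullet$ is a simplicial commutative monoid over $\bigsqcup_nR_n$. In particular, adding a fixed representation corresponds on the $E^2$-page to multiplying by its class.

\section{Semistable bundles and purity}\label{sec:bundles}

\subsection{Recollection}

Let $\Bun_{n,d}$ be the stack of all bundles, and let $e_1,\dots,e_{2g}$ be a basis of $H$. Slant products of the $i$-th Chern class of the universal bundle with a point, with $e_j$ and with $[\Sigma]$ give classes $a_i$, $b_i^j$ and $f_i$. Their degrees are $2i$, $2i-1$ and $2i-2$, and $f_1=d$. We identify the span of the $b_1^j$ with $H$. We use the following facts.
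\begin{enumerate}
\item[(F1)] $H^\ast(\Bun_{n,d})$ is the free graded commutative algebra on $a_i,b_i^j$ for $1\leq i\leq n$ and $f_i$ for $2\leq i\leq n$ \cite{AB}.
\item[(F2)] Restriction to $H^\ast(\Bun^{ss}_{n,d})$ is surjective. It is bijective in degrees less than $2c$, where $c$ is the least complex codimension of an unstable Harder--Narasimhan stratum \cite{AB}.
\item[(F3)] Let $G$ be the central extension of $\pi_1(\Sigma)$ in which the product of commutators is a central generator $J$, and let $\zeta=e^{2\pi id/n}$. The functor from unitary representations with $J\mapsto\zeta$ to semistable bundles of slope $d/n$ respects sums and tensoring with lines. It induces a homeomorphism $R_n\cong M(n,d)$ under which the irreducible locus is $M^s(n,d)$ \cite{NS}. It also induces a homotopy equivalence $\Hom_\zeta(G,U(n))_{hU(n)}\simeq\Bun^{ss}_{n,d}$ \cite{Da,Rade}.
\end{enumerate}
The stratum with subquotients of type $(n_i,d_i)$ has codimension $\sum_{i<j}(n_jd_i-n_id_j+n_in_j(g-1))$. Keeping only the terms with $i=1$ shows that
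\begin{equation}\label{eq:codim}
c\geq n\ \text{ in general},\qquad c\geq n+(n-1)(g-1)\ \text{ if }d=0.
\end{equation}
By (F2), the algebra (\ref{eq:A}) is a $\partial$-subalgebra of $\widehat A=\bigoplus_\ell H_\ast(\Bun_{\ell n_0,\ell d_0})$. Also, $H^w(\Bun^{ss}_{n,d})$ is pure of weight $w$, since the ring is generated by K\"unneth components of Chern classes.

\subsection{Collapse of the spectral sequences}

\begin{proof}[Proof of Theorem \ref{thm:model}]
Repeat Construction \ref{cons:bar} with the algebraic stacks $\bigsqcup_{\ell\geq1}\Bun^{ss}_{\ell n_0,\ell d_0}$ and $B\mathbb G_m$ in place of $\cX$ and $\mathcal L$. In charge $m$ this gives a pair of simplicial algebraic stacks of finite type, augmented over $M(n,d)$ and its strictly semistable locus. By (F3), the pair receives a levelwise homotopy equivalence from the unitary construction, compatibly with the augmentations. So the augmentations are isomorphisms on cohomology.

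Rational cochains on complex algebraic stacks lift functorially to the derived $\infty$-category of mixed Hodge structures, see \cite{Deligne} for simplicial schemes and \cite{Tubach} for stacks. Hence the duals of the spectral sequences of Theorem \ref{thm:ss} are spectral sequences of mixed Hodge structures. Each level of the simplicial stack is a disjoint union of finite quotients of products of stacks $\Bun^{ss}$ and $B\mathbb G_m$. Thus $E_1^{k,w}$ is pure of weight $w$. The differentials $d_r$ with $r\geq2$ change $w$, so they vanish, and $E_2^{k,w}$ is the weight $w$ piece of the abutment in degree $k+w$. This proves the two isomorphisms.

For the remaining claims, let $\lambda$ be the cap product with $a_1$. It is a derivation of $A$, since $a_1$ is additive. Twisting by a line with first Chern class $u$ sends $a_1$ to $a_1+nu$ in rank $n$. Therefore $\lambda\partial-\partial\lambda=n$ in rank $n$, on $A$ and hence on its Harrison homology $H_\ast(W)$. Suppose that $x\in H_\ast(W)$ is non-zero and $\partial x=0$. Choose $j\geq1$ minimal with $\lambda^jx=0$, which is possible as $\lambda$ lowers weight. Then $0=\lambda^j\partial x=jn\lambda^{j-1}x$, a contradiction. So $\partial$ is injective on $H_\ast(W)$. The exact sequence $0\to W\xrightarrow{\partial}W\to V\to0$ now gives
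\begin{equation}\label{eq:coker}
H_\ast(\QQ(A))=H_\ast(W)/\partial H_\ast(W).
\end{equation}

In resolution degree $k$ the Harrison complex is a quotient of $(A^+)^{\otimes(k+1)}$. So $H_k(\QQ(A))_m=0$ for $k\geq m$. Filtering $\Lambda V$ by word length gives the same bound for $\ZZ(A)$.
\end{proof}

\begin{corollary}\label{cor:hh}
Let $A$ be the algebra (\ref{eq:A}) for slope zero, and let $\Gamma=\pi_1(\Sigma)\times\Z^r$. For all $n$ and $r$ there are isomorphisms of graded vector spaces
\begin{align*}
H_\ast^{U(n)}(\Hom(\Gamma,U(n)))&\cong\HH_\ast^{(S^1)^r}(A)_n,\\
H_\ast(\Hom(\Gamma,U(n))/U(n))&\cong\HH_\ast^{(S^1)^r}(\ZZ(A))_n.
\end{align*}
\end{corollary}

\begin{proof}
By \cite[Proposition 3.6]{Gr}, passing from $\pi_1(\Sigma)$ to $\Gamma$ tensors the $\mathbb E_\infty$-spaces of homotopy orbits and of orbits with $(S^1)^r$. Choose a finite simplicial model $X_\bullet$ of this torus, and adjoin units to $\cX$ and $\cB_\bullet$. The two tensors are rationally equivalent to the realisations of $[k]\mapsto\cX^{X_k}$ and $[k]\mapsto\cB_k^{X_k}$. The $E^2$-pages of their spectral sequences are the right-hand sides above, by Lemma \ref{lem:bar}. Both simplicial stacks have algebraic models with pure cohomology, so the spectral sequences collapse as before.
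\end{proof}

\begin{remark}\label{rem:equivariance}
The mapping class group of $\Sigma$ relative to a disc acts on $G$ fixing $J$. It therefore acts on the spectral sequences of Theorem \ref{thm:ss}. By (F1) and (F2), its action on $A$ factors through $\mathrm{Sp}_{2g}(\Z)$ and extends to the algebraic group $\mathrm{Sp}(H)$. This group is reductive, so the resolutions and minimal models below can be chosen equivariantly. The identifications with $\p_m$ and $\h_{m-1}$ are then equivariant.
\end{remark}

\section{The stable locus and the lower central series}\label{sec:top}

From now on $A$ is the algebra (\ref{eq:A}). If $n_0=1$, we twist by a line bundle and assume $d_0=0$. Let $x_0\in A_1$ be the class of a point and $x_1=\partial x_0$. Choose a resolution $P$ in which $x_0$ is a basis vector of $V$, and put
\[
B=P/(x_0,x_1).
\]
As a graded algebra $B$ is free. It is quasi-isomorphic to the Koszul complex $A\otimes\Lambda(\sigma_0,\sigma_1)$ with $\delta\sigma_i=x_i$, where $\sigma_0$ and $\sigma_1$ have charge one and degrees $1$ and $3$.

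\begin{definition}
An element of charge $\ell$, weight $w$ and resolution degree $k$ has \emph{excess} $w-\ell$ and \emph{height} $k+w-2\ell$.
\end{definition}

Both quantities are additive under products. Differentials preserve excess and lower height by one.

\subsection{The homology of $B$}

Write $\omega=\sum\omega_{ij}\,e_i\otimes e_j$.

\begin{proposition}\label{prop:B}
The algebra $H_\ast(B)$ lies in non-negative excess, and the following hold.
\begin{enumerate}
\item[(i)] Its part $E$ of excess zero lies in resolution degree zero. If $n_0>1$, then $E=\Q\oplus H^\vee$ with trivial product. If $n_0=1$, then $E\cong H^\ast(\Sigma)$. In both cases charge equals weight on $E$.
\item[(ii)] If $n_0>1$, all classes of positive excess have height $\geq0$. If $n_0=1$, this holds in excess $\geq2$. The part of excess one is then an $E$-module $N=N_1\oplus N_2$, in charges one and two and in resolution degree zero. The product $H^\vee\otimes N_1\to N_2$ is dual, up to sign, to
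\begin{equation}\label{eq:N}
N_2^\vee=H\longrightarrow H\otimes\alt^2H=H\otimes N_1^\vee,\qquad v\mapsto\sum\omega_{ij}\,e_i\otimes(e_j\wedge v).
\end{equation}
\item[(iii)] All classes of charge $\ell\geq4$ have height $\geq2$, except possibly if $(g,n_0,\ell)=(2,1,4)$.
\end{enumerate}
In particular, $H_\ast(B)$ has height $\geq-2$, and height $\geq-1$ in positive excess.
\end{proposition}

\begin{proof}
The transpose of multiplication by $x_0$ on $\widehat A$ multiplies the total Chern class by $1+d_0[\mathrm{pt}]$. It is surjective by (F1). So $x_0$ is a non-zero-divisor in $\widehat A$, and hence in $A$. It follows that $H_\ast(B)$ consists of the cokernel of $x_1$ on $A/(x_0)$, in resolution degree zero, and $\sigma_1$ times its kernel, in resolution degree one.

\emph{The case $n_0>1$.} For $\ell\geq2$, multiplication by $x_0$ maps $\widehat A_{\ell-1}$ isomorphically onto $\widehat A_\ell$ in degrees less than $2(\ell-1)n_0$. In these degrees $A_{\ell-1}=\widehat A_{\ell-1}$, by (F2) and (\ref{eq:codim}). Thus $(A/(x_0))_\ell$ lies in degrees $\geq4(\ell-1)$, that is, in height $\geq2\ell-4$. In charge one, $A/(x_0)$ begins with $H^\vee$ in degree one. Finally, $\sigma_1$ has height one and excess one, and it is not a cycle. All claims follow.

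\emph{The case $n_0=1$.} We first treat the Koszul complex $\widehat B$ of $\widehat A$. Adding a trivial line bundle, twisted by a line with first Chern class $u$, sends $c_i$ to $c_i+uc_{i-1}$. The transposes of $x_0$ and $x_1$ are the coefficients of $u^0$ and $u^1$ in this substitution. For $\ell\geq1$ it follows that $(\widehat A/(x_0))_\ell$ is dual to the ideal
\[
I_\ell=(a_\ell,b_\ell^1,\dots,b_\ell^{2g},f_\ell)\subseteq H^\ast(\Bun_{\ell,0}).
\]
Set $I_0=\Q$. The transpose $I_\ell\to I_{\ell-1}$ of $x_1$ is linear over $H^\ast(\Bun_{\ell,0})$, and it lowers the index of each displayed generator by one. Here $a_0=1$ and $b_0^j=f_1=0$. This map is surjective, so $H_\ast(\widehat B)_\ell$ is dual to its kernel $J_\ell$.

For $\ell\geq3$ the generators of $I_\ell$ map to distinct free generators of $H^\ast(\Bun_{\ell-1,0})$. So $J_\ell$ is generated by $I_\ell^2$ and the Koszul relations. Those of least degree are $f_\ell b^j_{\ell-1}-b^j_\ell f_{\ell-1}$, of degree $4\ell-5$.

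The space $J_1$ is $H$ in degree one and $\alt^2H$ in degree two. The space $J_2$ begins with $\Q f_2$ in degree two and $f_2H$ in degree three. On a sum of two line bundles $f_2$ restricts to $\pm\omega$, and so $f_2v$ restricts to $\pm\omega\cdot(v\otimes1+1\otimes v)$. This gives the products in (i) and (ii).

It remains to compare $B$ with $\widehat B$. By (F2) and (\ref{eq:codim}), the module $\widehat A/A$ vanishes in charge $\leq1$. In charge $\ell\geq2$ it lies in degrees $\geq2\ell+2(\ell-1)(g-1)$. The charge $\ell$ part of $(\widehat A/A)\otimes\Lambda(\sigma_0,\sigma_1)$ therefore lies in degrees $\geq t_\ell$, where
\[
t_2=6,\qquad t_3=7,\qquad t_\ell=2\ell+2(\ell-3)(g-1)\quad(\ell\geq4).
\]
So $H_\ast(B)_\ell\to H_\ast(\widehat B)_\ell$ is bijective in degrees $\leq t_\ell-2$, and in all degrees if $\ell\leq1$. Hence the classes of charge $\ell\geq3$ have height $\geq0$. Having resolution degree at most one, they have excess $\geq2$. This proves (i) and (ii). If $\ell\geq4$ and $(g,\ell)\neq(2,4)$, then both $t_\ell-2$ and $4\ell-6$ are at least $2\ell+2$, which proves (iii).
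\end{proof}

\subsection{A lemma on the surface Lie algebra}

Let $U$ be the enveloping algebra of $\p$.

\begin{lemma}\label{lem:lie}
Let $\p=\Lie(H)/(\omega)$.
\begin{enumerate}
\item[(1)] The centraliser in $\p$ of a non-zero $x\in H$ is $\Q x$.
\item[(2)] A linear map $\phi\colon H\to U$ with $\phi(x)y=\phi(y)x$ for all $x,y$ is zero.
\item[(3)] A linear map $\phi\colon H\to\p$ with $[\phi(x),y]=[\phi(y),x]$ for all $x,y$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend a given $x\neq0$ to a symplectic basis $\alpha_1=x,\beta_1,\dots,\alpha_g,\beta_g$. The word $\alpha_g\beta_g$ is a leading term of $\omega$ and does not overlap itself. So the words not containing it form a basis of $U$. Right multiplication by $\alpha_1$ or $\beta_1$ takes such words to such words. Comparing last letters in $\phi(\alpha_1)\beta_1=\phi(\beta_1)\alpha_1$ proves (2).

The same basis shows that $F=\Q\langle\alpha_1,\beta_1\rangle\subseteq U$ is a free algebra, and that $U=F\oplus U'$ for a free $F$-bimodule $U'$. On a free bimodule the map $(p,q)\mapsto[p,\beta_1]-[q,\alpha_1]$ is injective, by exactness of the standard bimodule resolution of a free algebra. Hence
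\begin{equation}\label{eq:F}
[p,\beta_1]=[q,\alpha_1]\ \text{ in }U\quad\Longrightarrow\quad p,q\in F.
\end{equation}
An element commuting with $x$ thus lies in $F$, and so in $\Q[x]$. Since $\p\cap\Q[x]=\Q x$, this proves (1).

For (3), apply (\ref{eq:F}) to the two symplectic pairs $(\alpha_1,\beta_1)$ and $(\alpha_1,\beta_1+\alpha_2)$. The elements $\alpha_1,\beta_1,\alpha_2$ freely generate a subalgebra of $U$, so
\[
\phi(x)\in\Q\langle\alpha_1,\beta_1\rangle\cap\Q\langle\alpha_1,\beta_1+\alpha_2\rangle=\Q[x].
\]
Thus $\phi(x)\in\Q x$ for every $x$, and $\phi$ is a scalar $c$. Then $c[x,y]=c[y,x]$ forces $c=0$.
\end{proof}

\subsection{The minimal model}

Let $(\Lambda Y,\delta)\to B$ be a minimal model, so that $\delta Y$ is decomposable. A generator of negative excess and least charge would be a cycle and not a boundary. Hence $Y=Y^0\oplus Y^+$, with $Y^0$ of excess zero and $Y^+$ of positive excess. The subalgebra $C=\Lambda Y^0$ is then a minimal model of $E$.

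In both cases of Proposition \ref{prop:B}(i), the algebra $E$ is Koszul with quadratic dual $U$. For $n_0=1$ this follows from the monomial basis used above. Consequently $C$ is the Chevalley--Eilenberg complex of $\p$, and
\begin{equation}\label{eq:Y0}
Y^0_\ell=\p_\ell^\vee,\quad\text{in weight $\ell$ and resolution degree $\ell-1$.}
\end{equation}
So $Y^0$ has height $-1$, while $\mathrm{Tor}^C(\Q,\Q)=U^\vee$ has height zero.

Suppose that $X$ is a differential graded $C$-module in non-negative charge, with homology of height $\geq h$. Its filtration by charge has trivial modules as quotients. This shows that
\begin{equation}\label{eq:estimate}
H_\ast(\Q\otimes^{L}_CX)\ \text{ has height}\geq h,\qquad H_\ast(\Omega_C\otimes_CX)\ \text{ has height}\geq h-1.
\end{equation}

\begin{proposition}\label{prop:Y}
The space $Y^+$ has height $\geq0$.
\end{proposition}

\begin{proof}
Consider the minimal algebra $\Lambda Y^+=\Q\otimes_C^L\Lambda Y$. We claim that its homology has height $\geq0$. By (\ref{eq:estimate}) and Proposition \ref{prop:B}, only the part of excess one for $n_0=1$ needs an argument.

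This part is $\mathrm{Tor}^E(\Q,N)$. It is computed by the Koszul complex $U^\vee\otimes N_1\to U^\vee\otimes N_2$, whose terms have heights $0$ and $-1$. By (\ref{eq:N}), the transposed differential is
\begin{equation}\label{eq:transposed}
U\otimes H\longrightarrow U\otimes\alt^2H,\qquad \sum_lp_l\otimes e_l\mapsto\sum_{j,l}p_l\,e_j'\otimes(e_j\wedge e_l),
\end{equation}
where the $e_j'=\sum_i\omega_{ij}e_i$ form another basis of $H$. An element of the kernel gives a map $\phi(e'_l)=p_l$ as in Lemma \ref{lem:lie}(2), so it is zero. This proves the claim.

Now suppose that $y\in Y^+$ has negative height, and has least charge with this property. All decomposables of $\Lambda Y^+$ in this charge have height $\geq0$. So $y$ is a cycle, and by minimality it is not a boundary. This contradicts the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
In charge $m\geq2$ the algebras $P$ and $B$ have the same indecomposables, so $H_\ast(W)_m\cong Y_m$. By (\ref{eq:Y0}) and Proposition \ref{prop:Y}, this space vanishes below degree $2m-1$. In degree $2m-1$ it is $\p_m^\vee$, of weight $m$. As $\partial$ raises degree by two, (\ref{eq:coker}) shows that the same holds for $H_\ast(\QQ(A))_m$. Now apply Theorem \ref{thm:model}. The last statement is Poincar\'e duality. The group $\p_m$ is non-zero, because $\p$ surjects onto a free Lie algebra of rank $g\geq 2$.
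\end{proof}

\section{The first unstable cohomology group}\label{sec:low}

\subsection{The cofibre of stabilisation}

\begin{lemma}\label{lem:omega}
The homology of $\Omega_B$ has height $\geq-2$. Its part of height $-2$ is $H_1(\p;\p)^\vee$, and it lies in excess zero.
\end{lemma}

\begin{proof}
We may replace $B$ by $\Lambda Y=C\oplus I$, where $I$ is the ideal generated by $Y^+$. The part of $\Omega_{\Lambda Y}$ of excess zero is $\Omega_C$. This is the Chevalley--Eilenberg complex of $\p$ with coadjoint coefficients, so its homology in height $-q-1$ is $H_q(\p;\p)^\vee$. These groups vanish for $q\geq2$ if $\p$ is free. In the other case they are computed by the Koszul complex
\begin{equation}\label{eq:adjoint}
\p\longrightarrow H\otimes\p\longrightarrow\p,
\end{equation}
with maps $p\mapsto\sum\omega_{ij}\,e_i\otimes[e_j,p]$ and the bracket. So $H_2(\p;\p)$ is the centre of $\p$, which is zero by Lemma \ref{lem:lie}(1).

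The part of $\Omega_{\Lambda Y}$ of positive excess has a filtration with the three quotients
\[
\Omega_C\otimes_CI,\qquad I\otimes Y^+,\qquad C\otimes Y^+\cong I/I^2.
\]
We show that the homology of each has height $\geq-1$.

For the first, (\ref{eq:estimate}) and Proposition \ref{prop:B} leave only $\Omega_C\otimes_CN$ to be considered. This is the complex $\p^\vee\otimes N_1\to\p^\vee\otimes N_2$, in heights $-1$ and $-2$. Its transpose is (\ref{eq:transposed}) with the adjoint module $\p$ in place of $U$. That map is injective by Lemma \ref{lem:lie}(3).

For the second, filter by the charge of the factor $Y^+$. The claim follows because $H_\ast(I)$ has height $\geq-1$ and $Y^+$ has height $\geq0$.

For the third, filter $I^2=C\otimes\Lambda^{\geq2}Y^+$ by the charge of the factor $C$. Since $E$ has height $\geq-2$, so has $H_\ast(I^2)$. In the long exact sequence of $I^2\subseteq I$, a class of $I/I^2$ of height $h\leq-2$ lies between $H_\ast(I)$ in height $h$ and $H_\ast(I^2)$ in height $h-1$. Both vanish.
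\end{proof}

\begin{proposition}\label{prop:cofibre}
Let $\ell\geq4$ and $(g,n_0,\ell)\neq(2,1,4)$. In charge $\ell$, the homology of $\ZZ(A)/(x_0)$ vanishes in degrees $\leq2\ell$. In degree $2\ell+1$ it is $\h_{\ell-2}^\vee$, of weight $\ell+2$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:koszul} we may compute with $K'=K(P)/(x_0,x_1,sx_0)$. The filtration of Section \ref{sec:twisted} induces a filtration $F_0\subseteq F_1\subseteq\cdots$ of $K'$ with quotients $\Lambda_B^j\Theta$. Here $\Theta$ is the $B$-module freely generated by $s(W/\Q x_0)$, and there is an exact sequence
\begin{equation}\label{eq:theta}
0\longrightarrow B\cdot sx_1\longrightarrow\Theta\longrightarrow s\Omega_B\longrightarrow0.
\end{equation}
Note that $s$ raises height by three and excess by two. We need the homology of $K'$ in height $\leq1$.

By Proposition \ref{prop:B}(iii), $F_0=B$ has no homology of height $\leq1$ in charge $\ell$. The element $sx_1$ has height three and charge one, and $H_\ast(B)$ has height $-2$ only in charge two. So $B\cdot sx_1$ has no homology of height $\leq1$ in charge $\ell$ either. In this range the long exact sequences therefore give
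\[
H_\ast(F_1)\cong H_\ast(\Theta)\cong H_\ast(s\Omega_B).
\]
By Lemma \ref{lem:omega}, this is zero in height $\leq0$. In height one it is the dual of $H_1(\p;\p)_\ell=\h_{\ell-2}$, and it has excess two.

By (\ref{eq:theta}), the homology of $\Q\otimes_B\Theta$ is a subquotient of $\Q\, sx_1\oplus sY$. So it has height $\geq2$ and excess $\geq2$. Filtering by the charge of the factor $B$ shows that $H_\ast(\Lambda_B^j\Theta)$ has height $\geq2j-2$ and excess $\geq2j$. Thus $H_\ast(K'/F_1)$ has height $\geq2$ and excess $\geq4$. It contributes nothing in height $\leq1$, and the connecting map cannot hit the classes of excess two.
\end{proof}

\subsection{The stable homology}

For $n_0=1$ the next lemma also follows from \cite{Ramras}.

\begin{lemma}\label{lem:stable}
There is an isomorphism $H_\ast(\ZZ(A))[x_0^{-1}]\cong\Q[x_0^{\pm1}]\otimes\Lambda(H^\vee\oplus\Q y)$, with $H^\vee$ in degree one and $y$ in degree two.
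\end{lemma}

\begin{proof}
By (F2) and (\ref{eq:codim}) we have $A[x_0^{-1}]=\widehat A[x_0^{-1}]$. This is a commutative and cocommutative Hopf algebra. It therefore equals $\Q[x_0^{\pm1}]\otimes\Lambda\Pi$, where $\Pi$ is the space of primitives. By (F1), $\Pi$ is dual to the span of the K\"unneth components of positive degree of the classes $\mathrm{ch}_i$. So $\Pi_w$ has dimension $2g$ for odd $w$, and dimension two for even $w>0$.

Since $\partial$ is also a coderivation, it preserves $\Pi$, and $z=x_0^{-1}\partial x_0$ lies in $\Pi_2$. The element $z$ is non-zero, as it pairs with $a_1$ to $n_0$. Twisting multiplies the Chern character by $e^u$. So the transpose of $\partial$ sends each component of $\mathrm{ch}_i$ to the corresponding component of $\mathrm{ch}_{i-1}$, and $\partial\colon\Pi_w\to\Pi_{w+2}$ is bijective for $w\geq1$. Choose $y\in\Pi_2$ independent of $z$. Then $A[x_0^{-1}]$ is the free $\partial$-algebra on $x_0$, $\Pi_1=H^\vee$ and $y$, with $x_0$ inverted.

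Multiply $\Pi_1$ and $y$ by a power of $x_0$, so that they lie in $A^+$. Let $P'$ be the free $\partial$-algebra on these elements and $x_0$, and choose a resolution $P\supseteq P'$. The inclusion becomes a quasi-isomorphism after inverting $x_0$. So do the induced maps on K\"ahler differentials and their symmetric powers, and hence so does $K(P')\to K(P)$. The result follows from Lemma \ref{lem:koszul}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}]
Write $M_\ell=M(\ell n_0,\ell d_0)$, and let $S^i$ be the part of degree $i$ of $H^\ast(\Pic^0\Sigma)\otimes\Q[\theta]$. By Theorem \ref{thm:model}, multiplication by $x_0$ on $H_\ast(\ZZ(A))$ is the associated graded, for the weight filtration, of the maps induced by $M_{\ell-1}\to M_\ell$. These maps add a fixed stable bundle.

Our hypotheses ensure that Proposition \ref{prop:cofibre} applies to every $\ell\geq m+1$. So for these $\ell$ the map $H_i(M_{\ell-1})\to H_i(M_\ell)$ is bijective when $i\leq2\ell-1$. With Lemma \ref{lem:stable} this gives
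\begin{equation}\label{eq:dim}
\dim H^i(M_\ell)=\dim S^i\qquad\text{for }\ell\geq m\text{ and }i\leq2\ell+1.
\end{equation}

We next show that $S^i\to H^i(M_\ell)$ is injective for $\ell\geq m$ and $i\leq2m+3$. Let $M'\subseteq M_\ell$ be a fibre of the determinant. It is projective, of dimension at least $m^2-1\geq m+1$. Consider a class $\sum_{j\leq r}\eta_j\theta^j$ with $\eta_j\in H^\ast(\Pic^0\Sigma)$, $\eta_r\neq0$ and $r\leq m+1$. Pull it back along the tensor product map $\Pic^0\Sigma\times M'\to M_\ell$. The K\"unneth component of degree $2r$ on $M'$ is $[\ell n_0]^\ast\eta_r\otimes(\theta|_{M'})^r$, which is non-zero. This proves injectivity. Together with (\ref{eq:dim}) it proves the first assertion of the theorem.

It also shows that $H^i(M_{m+1})=S^i$ for $i\leq2m+3$. The map $M_m\to M_{m+1}$ is finite, so it pulls an ample class back to an ample class. It is therefore injective on cohomology in these degrees, and surjective on homology. By strictness, the same holds on the graded pieces of the weight filtration. The long exact sequence for multiplication by $x_0$ and Proposition \ref{prop:cofibre}, for $\ell=m+1$, now give
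\[
0\longrightarrow\h_{m-1}^\vee\longrightarrow\gr^WH_{2m+2}(M_m)\longrightarrow\gr^WH_{2m+2}(M_{m+1})\longrightarrow0.
\]
The outer terms have the distinct weights $m+3$ and $2m+2$. So $W_{m+3}H^{2m+2}(M_m)\cong\h_{m-1}$, and this subspace is a complement to $S^{2m+2}$.

It remains to see that $\h_{m-1}\neq0$. The elements $x=\alpha_1$, $y=\beta_1$ and $z=\alpha_2$ freely generate a Lie subalgebra of $\p$. By the Leibniz rule, $[x,\ad_z^{m-1}y]+(-1)^{m-1}[y,\ad_z^{m-1}x]=[z,p]$ for some $p$. So
\[
x\otimes\ad_z^{m-1}y+(-1)^{m-1}y\otimes\ad_z^{m-1}x-z\otimes p
\]
is a non-zero cycle in $H\otimes\p_m$. This suffices if $\p$ is free. Otherwise, suppose that it is the boundary of $q\in\p_{m-1}$ in (\ref{eq:adjoint}). Its component along $\beta_2$ vanishes, so $[\alpha_2,q]=0$. As $m\geq3$, Lemma \ref{lem:lie}(1) gives $q=0$, a contradiction.
\end{proof}

\section{Examples}\label{sec:example}

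Let $p_m=\dim\p_m$. The algebra $U$ has Hilbert series $(1-2gt+t^2)^{-1}$ if $n\mid d$, and $(1-2gt)^{-1}$ otherwise. The Poincar\'e--Birkhoff--Witt theorem gives
\[
p_m=\frac1m\sum_{j\mid m}\mu(m/j)L_j,\qquad
L_j=\begin{cases}(g+\sqrt{g^2-1})^j+(g-\sqrt{g^2-1})^j&\text{if }n\mid d,\\ (2g)^j&\text{if }n\nmid d.\end{cases}
\]
By Theorem \ref{thm:top}, this is the last non-zero Betti number of $M^s(n,d)$ for $m\geq 2$.

\begin{example}
Let $g=n=2$ and $d=0$, so that $p_2=5$. The bundles with trivial determinant form $\C P^3$, and the strictly semistable ones form the Kummer quartic \cite{NR}. The quartic has second Betti number six. So the compactly supported cohomology of its complement begins in degree three with dimension five, in agreement with Theorem \ref{thm:top}.
\end{example}

Counting dimensions in (\ref{eq:adjoint}), and in its analogue for a free Lie algebra, gives the following.

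\begin{corollary}
Let $m\geq3$ and $(g,n)\neq(2,3)$. Then
\[
b_{2m+2}(M(n,d))=\sum_{j=0}^{m+1}\binom{2g}{2j}+2g\,p_m-p_{m+1}-\begin{cases}p_{m-1}&\text{if }n\mid d,\\ 0&\text{if }n\nmid d.\end{cases}
\]
\end{corollary}

\begin{example}
Let $g=3$ and $d=0$. Then $p_2,\dots,p_6$ are $14$, $64$, $280$, $1344$ and $6496$. The Poincar\'e polynomial of $\Hom(\pi_1(\Sigma),U(3))/U(3)$ begins
\[
1+6t+16t^2+26t^3+31t^4+32t^5+32t^6+32t^7+122t^8+\cdots.
\]
In ranks four and five, the first Betti numbers to differ from their stable value $32$ are $b_{10}=304$ and $b_{12}=1320$.
\end{example}

\end{document}
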